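# Calibrating Large-Scale $t$-tests in the Optimal Range $\log p=o(n)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how many one-sample $t$-tests can be accurately calibrated from $n$ observations when the populations are unknown and signals are sparse. For skewed populations, normal calibration requires $\log p=o(n^{1/3})$, and the bootstrap is known to work for $\log p=o(n^{1/2})$ under six moments. We construct an estimator of the average null tail of the $t$ statistics whose relative error vanishes whenever $\log p=o(n)$. The standardized null variables need only have uniformly integrable squares. They may be skewed, discrete, differently distributed and weakly dependent. Under independence, the resulting Benjamini–Hochberg procedure has false discovery rate (FDR) tending to the nominal level, with no condition on signal strength. Under weak dependence, its false discovery proportion tends to that level once there are enough detectable signals. The range is optimal: if $\log p\ge cn$, no procedure can both control the FDR and reliably find signals, however strong they are.

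**Keywords**: Analytic continuation; Moderate deviation; Multiple comparisons; Self-normalized sum; Sign flipping; Skewness

## 1 Introduction

Suppose that we observe $n$ independent copies $(X_{i1},\dots,X_{ip})$ of a random vector $(X_1,\dots,X_p)$ with means $\mu_j$ and variances $\sigma_j^2$. We wish to test $\mathbb H_{0j}:\mu_j=0$ against $\mu_j\neq0$ for every $j$. Student's statistic is $T_j=Y_j\{(n-1)/(n-Y_j^2)\}^{1/2}$, where
$$
Y_j=V_j^{-1}\sum_{i=1}^nX_{ij},\qquad V_j^2=\sum_{i=1}^nX_{ij}^2,
$$
so thresholding $|T_j|$ is the same as thresholding $|Y_j|$. Given $p$-values $P_1,\dots,P_p$ and a level $\alpha\in(0,1)$, the method of Benjamini and Hochberg (1995), BH for short, computes
$$
R=\max\big\{0\le k\le p:\#\{j:P_j\le\alpha k/p\}\ge k\big\}
$$
and rejects the $R$ hypotheses with $P_j\le\alpha R/p$. To attain the level $\alpha$, one must know null probabilities as small as $\alpha/p$ with small relative error.

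Fan, Hall and Yao (2007) asked how large $p$ may then be. For the familywise error rate they obtained $\log p=o(n^{1/3})$ with normal calibration and $\log p=o(n^{1/2})$ with the bootstrap. Liu and Shao (2014) established the same two ranges for the FDR, and showed that beyond the first one skewness can drive the FDR of normal calibration to one. Their result for the second range assumes sub-Gaussian tails, or six moments for a regularized bootstrap. It also requires at most $p^\eta$ signals, $\eta<1$, of which a diverging number are strong. Chang, Shao and Zhou (2016) treated two samples. Zou, Ren, Guo and Li (2020), whose paper is our starting point, replaced resampling by a reflection argument with a data-driven skewness correction. They proved FDR control for $\log p=o(n^{1/3})$ and conjectured that their results extend to $o(n^{1/2})$. The recent approximations of Chernozhukov and Chetverikov (2026) allow general dependence, in ranges that do not exceed $o(n^{1/3})$ for skewed data.

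Two ways of going further are known, and each has a price. Sign flips or permutations pooled across hypotheses give finite-sample guarantees (Barber and Samworth, 2025; Ignatiadis and Roquain, 2026), but only if the null distributions have the corresponding invariance. Alternatively, the logarithmic asymptotics of Shao (1997) suggest inflating the normal threshold by a fixed factor. The $p$-values that matter are then too large by a power of $p$. As far as we know, it has remained open whether accurate calibration is possible for asymmetric populations beyond $\log p=o(n^{1/2})$.

We show that it is possible up to $\log p=o(n)$, and that this is the limit. Under the same sparsity condition as Liu and Shao (2014), and with barely more than a finite variance, we prove that

- (a) the average null tail of the $t$ statistics can be estimated with uniformly vanishing relative error;
- (b) BH with this estimate has FDR tending to $\alpha$, and is asymptotically equivalent to an oracle that knows the null populations;
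- (c) when $\log p\ge cn$, FDR control and reliable detection are incompatible for every procedure, even with bounded data.

Zou et al. (2020) observed that a large number of hypotheses can help to correct for skewness. Our construction uses it to correct for asymmetry to all relevant orders at once.

Section 2 defines the procedure and states the results, Section 3 gives two extensions, and Section 4 discusses limitations. All proofs are in the Appendix.

**Notations.** The null and non-null index sets are $\mathcal I_0$ and $\mathcal I_1$, of sizes $p_0$ and $p_1$. The false discovery proportion (FDP) is the number of rejected nulls divided by $R\vee1$, and its mean is the FDR. We put $\Lambda=(\log p)^{1/2}$ and $0/0=0$, and write $\bar\Phi$ for the standard normal tail. Limits are taken as $n,p\to\infty$, and the distributions may change with $n$.

## 2 A Pooled Calibration and its Theoretical Properties

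### 2.1 The calibration

Our target is the average null tail
$$
G(x)=\frac1p\sum_{j\in\mathcal I_0}\Pr(|Y_j|\ge x).
$$
Let $a_{ij}=X_{ij}/V_j$. For complex $z$ and $\rho$, define
$$
\Pi_j(z,\rho)=\prod_{i=1}^n\{\cosh(za_{ij})+\rho\sinh(za_{ij})\}=\sum_{k=0}^n\Pi_{jk}(z)\rho^k .
$$
For $\rho\in[-1,1]$, this is the conditional moment generating function of $Y_j$ after the observations are multiplied by independent signs of mean $\rho$. The value $\rho=0$ gives the usual sign-flip distribution, which is correct for symmetric populations. The values $\rho=\pm1$ give $e^{\pm zY_j}$, so the terms with even $k$ add up to $\cosh(zY_j)$.

The full sum is unbiased for $\mathbb E\cosh(zY_j)$, but it is too variable and too sensitive to signals to be useful. We therefore stop at degree $d=\lfloor\varepsilon\log p\rfloor$, for a small $\varepsilon>0$. The procedure, which we call *pooled sign extrapolation* (PSE), is as follows.

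- *Step 1.* Form
$$
\hat M_j(z)=\sum_{k\le d,\ k\text{ even}}\Pi_{jk}(z),\qquad \hat M(z)=\frac1p\sum_{j=1}^p\mathbb I(|Y_j|\le\Lambda)\,\hat M_j(z).
$$
- *Step 2.* For $x\ge0$, with $z=x(1+\mathrm is)$, compute the real number
$$
\hat G(x)=2\bar\Phi(x)+\frac1\pi\int_{-1}^1\{\hat M(z)-e^{z^2/2}\}\,e^{-zx}\,\frac{ds}{1+\mathrm is}.\tag{2.1}
$$
- *Step 3.* Apply BH to $\hat P_j=\hat G(|Y_j|\wedge2\Lambda)$, $1\le j\le p$.

Formula (2.1) is normal calibration plus a correction obtained by truncated Laplace inversion. No resampling is needed. Each value of $\hat M$ costs $O\{np(d+1)\}$ operations, by multiplying the factors of $\Pi_j$ modulo $\rho^{d+1}$.

Two facts make the method work. First, for a null variable with skewness $\varsigma$, one expects $\mathbb E\Pi_j(z,\rho)$ to be roughly $\exp\{z^2/2-\rho\varsigma z^3/(3\sqrt n)\}$. For $|z|=O(\Lambda)$ the coefficient of $\rho$ is $o(\log p)$ precisely when $\log p=o(n)$, and then the terms beyond degree $d$ have negligible mean. Lemma A.2 gives a rigorous version that needs no third moment. Second, truncation at degree $d$ makes each summand of $\hat M$ at most a small power of $p$ times its natural size. A single summand is a poor estimate, but the average of $p$ of them is accurate.

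**Remark 1.** The expansion in $\rho$ is the Fourier–Walsh expansion under the noise operator (O'Donnell, 2014). Unbiased estimation of a polynomial of logarithmic degree is a familiar device in functional estimation (Lepski, Nemirovski and Spokoiny, 1999; Cai and Low, 2011). Bickel and Yahav (1988) extrapolated resampling distributions, and Jin and Cai (2007) estimated a Gaussian null from a transform pooled across tests. The values $G(|Y_j|)$ are compound $p$-values (Armstrong, 2022; Barber and Samworth, 2025).

### 2.2 Theoretical results

Fix $\gamma\in(0,1)$.

**Assumption 1** (Moments). For $j\in\mathcal I_0$ we have $0<\sigma_j<\infty$, and the squares of $Z_j=X_j/\sigma_j$ are uniformly integrable. Equivalently,
$$
\Delta(w):=\sup_n\max_{j\in\mathcal I_0}\mathbb E\{Z_j^2\min(1,\sqrt w\,|Z_j|)\}\to0\quad\text{as }w\downarrow0 .
$$

**Assumption 2** (Sparsity). $p_1\le p^{1-\gamma}$.

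**Assumption 3** (Dependence). Let $\mathrm{mc}(X_j,X_k)$ be the supremum of the correlation between $f(X_j)$ and $g(X_k)$ over square-integrable $f$ and $g$. Then
$$
r_p:=\max_{j\in\mathcal I_0}\sum_{k\in\mathcal I_0}\mathrm{mc}(X_j,X_k)\le p^{1-\gamma}.
$$

**Assumption 4** (Degree). One of the following holds.

- (i) $\varepsilon$ is fixed and $\varepsilon\le\varepsilon_0$, where $\varepsilon_0>0$ depends only on $\gamma$ and is given in Appendix B.
- (ii) $\varepsilon=\{\log(n/\log p)\}^{-1/2}$, and $\sup_n\max_{j\in\mathcal I_0}\mathbb E|Z_j|^{2+\kappa}<\infty$ for some $\kappa>0$.

**Remark 2.** Choice (ii) requires no knowledge of $\gamma$ or $\kappa$. These assumptions place no restriction on the distributions of the non-null variables. If each $X_j$ is dependent with at most $r$ others, as in Zou et al. (2020), then $r_p\le r+1$. If the $X_j$ are coordinatewise transformations of a Gaussian vector, then $r_p$ is at most the largest absolute row sum of its correlation matrix (Gebelein, 1941).

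#### 2.2.1 Estimation of the null tail

Our main result is the following.

**Theorem 1.** *Suppose Assumptions 1–4 hold and $\log p=o(n)$. Then*
$$
\sup_{0\le x\le2\Lambda}\left|\frac{\hat G(x)}{G(x)}-1\right|\to0\quad\text{in probability}.
$$
*Moreover $G(2\Lambda)=p^{-2+o(1)}$, so the supremum covers every threshold that BH can use.*

Define the oracle $p$-values $P_j=G(|Y_j|\wedge2\Lambda)$, and let $\mathcal R^*(\alpha)$ be the set that BH rejects with them. If the null variables share one distribution up to scale, these are the exact $p$-values multiplied by $p_0/p=1-o(1)$, apart from the harmless cap at $2\Lambda$.

**Corollary 1.** *Assume the conditions of Theorem 1.*

*(i) There is $\delta_n\to0$ such that, with probability tending to one, the set $\mathcal R$ rejected by PSE satisfies*
$$
\mathcal R^*\{\alpha/(1+\delta_n)\}\subseteq\mathcal R\subseteq\mathcal R^*\{\alpha/(1-\delta_n)\}.
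$$

*(ii) The rule that rejects when $\hat P_j\le\alpha/p$ has familywise error rate at most $\alpha+o(1)$. If the null variables are independent, this rate tends to $1-e^{-\alpha}$.*

#### 2.2.2 Independent case

**Theorem 2.** *Suppose Assumptions 1, 2 and 4 hold and $\log p=o(n)$. If the null variables are independent of one another and of the non-null variables, then the FDR of PSE tends to $\alpha$.*

The signals may be arbitrarily weak, or absent. Theorem 2 does not follow from Theorem 1 alone, since BH can exceed its level even with exact independent compound $p$-values (Barber and Samworth, 2025). The proof also uses the fact that all the null tails have the same local shape.

#### 2.2.3 Dependent case

**Theorem 3.** *Assume the conditions of Theorem 1. Suppose there are a constant $c>0$ and a set $\mathcal S\subseteq\mathcal I_1$ of size $\beta_p$, with $\beta_p/r_p\to\infty$, such that*
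$$
|\mu_j|/\sigma_j\ge(1+c)\{2\log(p/\beta_p)/n\}^{1/2},\qquad j\in\mathcal S,
$$
*and the variables $(X_j-\mu_j)^2/\sigma_j^2$, $j\in\mathcal S$, are uniformly integrable. Then, in probability, the FDP of PSE tends to $\alpha$ and the rejected fraction of $\mathcal S$ tends to one. In particular, the FDR tends to $\alpha$.*

Up to the factor $1+c$, this signal size is the boundary for recovering $\beta_p$ signals from independent Gaussian data with known variance (Arias-Castro and Chen, 2017).

#### 2.2.4 Optimality of the range

**Theorem 4.** *Fix $c>0$, and let $\log p\ge cn$ and $1\le p_1\le p^{1-\gamma}$. For every $A>0$, possibly depending on $n$, there are distributions $F_0$ and $F_1$ with the following properties.*

*(i) $F_0$ has mean zero, and the mean of $F_1$ is at least $A$ standard deviations. After standardization, both are bounded by a constant depending only on $c$ and $\gamma$.*

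*(ii) Consider the models in which $X_1,\dots,X_p$ are independent, $p_1$ of them have law $F_1$, and the others have law $F_0$. Any procedure with FDR at most $\alpha+o(1)$ in all these models has, in one of them, probability at most $\alpha+o(1)$ of rejecting anything. This holds even if the procedure knows $F_0$, $F_1$ and $p_1$.*

Thus no procedure achieves the conclusions of Theorem 3 when $\log p\ge cn$, for any $c>0$.

## 3 Extensions

### 3.1 One-sided tails

Include the odd $k\le d$ in $\hat M_j$, and divide the right side of (2.1) by two. The resulting estimator satisfies Theorem 1 with $p^{-1}\sum_{j\in\mathcal I_0}\Pr(Y_j\ge x)$ in place of $G(x)$. The proof is unchanged, with $e^{zY_j}$ replacing $\cosh(zY_j)$.

### 3.2 Two samples of equal size

Given a second, independent sample $(X'_{ij})$ of size $n$, apply PSE to the differences $X_{ij}-X'_{ij}$. Theorems 1–3 then apply to the hypotheses of equal means, with $\sigma_j^2$ the sum of the two variances. Assumption 1 for the differences follows from the same condition on each centered sample. The two populations need not have the same shape, whereas permutation calibration relies on this.

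## 4 Concluding Remarks

For sparse and weakly dependent problems, the $t$ statistic can be calibrated accurately throughout $\log p=o(n)$. Skewness and heavy tails do not shorten this range.

The results are asymptotic, and we have not studied finite-sample performance numerically. Assumption 2 excludes $p_1=p^{1-o(1)}$, and Assumption 3 excludes pervasive common factors. Both cases remain open here, as do two samples of unequal size. Finally, we exceed the range conjectured by Zou et al. (2020) with a different procedure, so their conjecture about their own procedure is not decided.

## Appendix: Proofs

### Appendix A: Lemmas

Let $X$ have mean zero and variance one, with $\mathbb E\{X^2\min(1,\sqrt w|X|)\}\le\Delta(w)$ for all $w>0$. Let $V$, $Y$ and $\Pi$ be computed from $n$ independent copies $X_1,\dots,X_n$ of $X$. By scale invariance this covers each null variable and its negative. The law of $X$ may change with $n$, so every limit below is uniform over $\mathcal I_0$. We assume $\log p=o(n)$, and put
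$$
\Psi(z,\rho)=\mathbb E\Pi(z,\rho),\qquad M(z)=\Psi(z,1)=\mathbb Ee^{zY},\qquad\psi(t)=1/(1+t^2).
$$
The letters $C,C_1,C_2$ denote absolute constants, and $C$ may change between occurrences. The lemmas are proved in Appendix C.

The first lemma holds for any data, null or not.

**Lemma A.1.** *Let $z\in\mathbb C$ and $\beta\ge0$ satisfy $|\cosh(za)|\le e^{\beta a^2}$ for all real $a$. Then*
$$
|\Pi(z,\rho)|\le\exp\{\beta+|\rho||z||Y|+C_1|\rho||z|^2\},\qquad|\rho|\le1 .
$$
*One may always take $\beta=(\operatorname{Re}z)^2/2$. For each $K\ge1$ there is $c_K>0$ such that one may take $\beta=(1/2-c_K)(\operatorname{Re}z)^2$ whenever $\operatorname{Re}z/2\le|\operatorname{Im}z|\le3K\operatorname{Re}z$.*

The second is the key estimate. A zero mean keeps $\Psi$ under control far outside the interval where $\rho$ has a probabilistic meaning.

**Lemma A.2.** *There is $L_n\to\infty$ such that, for each fixed $K$ and all large $n$,*
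$$
|\Psi(z,\rho)|\le Ce^{2|z|^2},\qquad|z|\le K\Lambda,\quad|\rho|\le L_n .
$$
*In particular, $\mathbb Ee^{t|Y|}\le Ce^{2t^2}$ for $0\le t\le K\Lambda$. Under the moment condition of Assumption 4-(ii), $\log L_n$ is eventually at least a positive constant times $\log(n/\log p)$.*

The third is a saddlepoint estimate. Its two-parameter tilt goes back to Shao (1997) and Jing, Shao and Zhou (2004). We need a uniform local version that assumes no density.

**Lemma A.3.** *Let $x\to\infty$ with $x=o(\sqrt n)$. There are $\lambda\sim x$ and $I\sim x^2/2$ such that $H=\lambda(Y-x)$ satisfies*
$$
xe^{I}\,\mathbb E\{e^Hf(H)\}\to(2\pi)^{-1/2}\int f(h)\,dh
$$
*for every fixed $f$ with finitely many discontinuities and $f/\psi$ bounded. Consequently, uniformly for bounded $s$,*
$$
\Pr(Y\ge x+s/x)\sim e^{-s-I}/(x\sqrt{2\pi}).\tag{A.1}
$$

The fourth shows that a short contour suffices for Laplace inversion.

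**Lemma A.4.** *If $x\to\infty$ and $x\le2\Lambda$, then*
$$
\Pr(Y\ge x)\sim\frac1{2\pi\mathrm i}\int_{x-\mathrm ix}^{x+\mathrm ix}M(z)e^{-zx}\,\frac{dz}z .
$$

We also use a theorem of Witsenhausen (1975): the maximal correlation between the two halves of $n$ i.i.d. pairs equals that of a single pair. Hence, if $f_j$ is a square-integrable function of $(X_{1j},\dots,X_{nj})$,
$$
\operatorname{Var}\Big(\sum_{j\in\mathcal I_0}f_j\Big)\le r_p\sum_{j\in\mathcal I_0}\operatorname{Var}(f_j).\tag{A.2}
$$

### Appendix B: Proofs of the theorems

**Proof of Theorem 1.** Choose $\varepsilon_0\le1/16$ so that
$$
\varepsilon\log(1/\varepsilon)+(4+16C_1)\varepsilon\le\gamma/16\qquad\text{for }0<\varepsilon\le\varepsilon_0 .
$$
In both cases of Assumption 4, eventually $\varepsilon\le\varepsilon_0$, and $\varepsilon\log L_n\to\infty$.

*Step 1: the pooled transform.* Let $M_0(z)=p^{-1}\sum_{j\in\mathcal I_0}\mathbb E\cosh(zY_j)$, and let $|z|\le4\Lambda$. Cauchy's estimate on $|\rho|=\varepsilon$ and Lemma A.1 give, for every $j$,
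$$
\begin{aligned}
|\hat M_j(z)|&\le2\varepsilon^{-d}\exp\{(\operatorname{Re}z)^2/2+4\varepsilon\Lambda|Y_j|+16C_1\varepsilon\Lambda^2\}\\
&\le2p^{\gamma/16}\exp\{(\operatorname{Re}z)^2/2+\Lambda(|Y_j|-\Lambda)_+/4\}.
\end{aligned}\tag{B.1}
$$
The difference $\hat M(z)-M_0(z)$ has four parts. In units of $e^{(\operatorname{Re}z)^2/2}$, they are bounded as follows.

1. The non-null summands contribute at most $2p^{\gamma/16-\gamma}$, by (B.1).
2. The null summands together have standard deviation at most $2p^{\gamma/16-\gamma/2}$, by (B.1) and (A.2).
3. Removing the indicator from a null summand changes its mean by at most
$$2p^{\gamma/16}\,\mathbb Ee^{\Lambda(|Y_j|-\Lambda)/4}\le Cp^{\gamma/16-1/8},$$
by (B.1) and Lemma A.2.
4. For a null $j$, Cauchy's estimate on $|\rho|=L_n$ and Lemma A.2 give
$$|\mathbb E\cosh(zY_j)-\mathbb E\hat M_j(z)|\le Ce^{2|z|^2}\sum_{k>d}L_n^{-k}\le Cp^{32-\varepsilon\log L_n}.$$

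Thus $D_0(z)=e^{-(\operatorname{Re}z)^2/2}|\hat M(z)-M_0(z)|$ has mean at most $Cp^{-\gamma/16}$. The function $\hat M-M_0$ is entire. Apply the mean value inequality on discs of radius $1/\Lambda$, over which $(\operatorname{Re}z)^2$ varies by $O(1)$. This yields
$$
\mathbb E\sup_{|z|\le3\Lambda}D_0(z)\le C\Lambda^2\int_{|z|\le4\Lambda}\mathbb ED_0(z)\,d(\text{area})\le C\Lambda^4p^{-\gamma/16}.
$$
Let $\tilde G$ be (2.1) with $M_0$ in place of $\hat M$. It is nonrandom and continuous. On the contour in (2.1) we have $\operatorname{Re}z=x$, $|e^{-zx}|=e^{-x^2}$ and $|z|\le3\Lambda$. Therefore
$$
\sup_{0\le x\le2\Lambda}e^{x^2/2}|\hat G(x)-\tilde G(x)|=O_p(p^{-\gamma/20}).\tag{B.2}
$$

*Step 2: inversion.* We claim that, uniformly on $[0,2\Lambda]$,
$$
\tilde G(x)/G(x)\to1,\qquad G(x)=e^{-x^2/2}p^{o(1)}.\tag{B.3}
$$
It suffices to consider sequences $x=x_n$ that are bounded or tend to infinity.

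Suppose $x$ is bounded. By Assumption 1, the central limit theorem and the law of large numbers, each null $Y_j$ is asymptotically standard normal, uniformly in $j$. The exponential bound in Lemma A.2 and $p_0/p\to1$ give $M_0(z)\to e^{z^2/2}$ locally uniformly. Both $\tilde G(x)$ and $G(x)$ therefore equal $2\bar\Phi(x)+o(1)$.

Suppose $x\to\infty$. By (A.1), $G(x)=\exp\{-x^2/2+o(x^2)\}$. Rewriting (2.1),
$$
\tilde G(x)=\frac1{\pi\mathrm i}\int_{x-\mathrm ix}^{x+\mathrm ix}M_0(z)e^{-zx}\frac{dz}z+\Big\{2\bar\Phi(x)-\frac1{\pi\mathrm i}\int_{x-\mathrm ix}^{x+\mathrm ix}e^{z^2/2-zx}\frac{dz}z\Big\}.
$$
The Gaussian integral over the whole vertical line equals $2\bar\Phi(x)$, so the term in braces is $O(e^{-x^2})=o\{G(x)\}$. The first term is $G(x)\{1+o(1)\}$, by Lemma A.4 applied to each $\pm Y_j$. This proves (B.3), and the theorem follows from (B.2) and (B.3). $\square$

**Three consequences.** Choose $\delta_n\to0$, with $\delta_n\ge p^{-1/2}$, such that the event
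$$
\mathcal G=\Big\{\sup_{[0,2\Lambda]}|\hat G/G-1|\le\delta_n\Big\}
$$
has probability tending to one. For $j\in\mathcal I_0$ put $F_j(t)=\Pr(P_j\le t)$.

First, $G$ is nonincreasing, $G(0)\to1$ and $G(2\Lambda)=o(1/p)$. By (B.3) and the continuity of $\tilde G$, its jumps on $[0,2\Lambda)$ are uniformly $o(G)$. Hence
$$
\sum_{j\in\mathcal I_0}F_j(t)=pt\{1+o(1)\}\quad\text{uniformly for }\alpha/(2p)\le t\le1.\tag{B.4}
$$

Second, choose $x_p$ with $\tilde G(x_p)=\alpha/p$, so that $x_p\sim\sqrt2\Lambda$. By (A.1), replacing $x_p$ by $x_p+s/x_p$ multiplies each null tail, and hence $G$, by $e^{-s}\{1+o(1)\}$. It follows that $F_j(t\alpha/p)\sim t\Pr(|Y_j|\ge x_p)$. In particular,
$$
F_j(t\alpha/p)\sim tF_j(\alpha/p),\qquad\max_jF_j(\alpha/p)\to0,\tag{B.5}
$$
uniformly in $j$ and in $t$ in compact subsets of $(0,\infty)$.

Third, let $S(k)$ and $S^*(k)$ count the nulls with $\hat P_j\le\alpha k/p$ and with $P_j\le\alpha k/p$, respectively. By (B.4) and (A.2), $S^*(k)$ has mean $\alpha k\{1+o(1)\}$ and variance at most $r_p$ times its mean. Fix $e\in(0,1-\alpha)$, and apply Chebyshev's inequality at the points $(m/2)(1+e/4)^l$, $l\ge0$. On $\mathcal G$, the count $S(k)$ lies between the values $S^*\{k/(1\pm\delta_n)\}$. Monotonicity then gives, for any $1\le m\le p$,
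$$
\Pr\Big(\sup_{m\le k\le p}\Big|\frac{S(k)}{\alpha k}-1\Big|>e\Big)\le\frac{Cr_p}{\alpha e^3m}+o(1).\tag{B.6}
$$

**Proof of Corollary 1.** On $\mathcal G$ we have $(1-\delta_n)P_j\le\hat P_j\le(1+\delta_n)P_j$ for all $j$. Part (i) follows from the monotonicity of BH. Part (ii) follows from (B.4) with the union bound, and under independence from (B.4) and (B.5). $\square$

**Proof of Theorem 2.** Here $r_p=1$. Let $\hat G_j$ be (2.1) with the $j$th summand deleted from $\hat M$. By (B.1) and (B.3), $|\hat G_j-\hat G|/G\le p^{-1+\gamma/16+o(1)}\le\delta_n$. The event
$$
\mathcal G_j=\Big\{\sup_{[0,2\Lambda]}|\hat G_j/G-1|\le2\delta_n\Big\}
$$
therefore contains $\mathcal G$. Fix an integer $m$, put $\tau=\min(R\vee1,m)$, and define
$$
U=\sum_{j\in\mathcal I_0}\mathbb I(\mathcal G_j)\,\mathbb I(\hat P_j\le\alpha\tau/p)/\tau .
$$
On $\mathcal G$, we have $U=\mathrm{FDP}$ if $R\le m$. If $R>m$, then $U=S(m)/m$ and $\mathrm{FDP}=S(R)/R$, and (B.6) applies to both. In all cases $U\le\max\{1,S^*(2m)/m\}$, whose second moment is bounded by a constant not depending on $m$. Hence
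$$
\lim_{m\to\infty}\limsup_n\mathbb E|U-\mathrm{FDP}|=0,
$$
and it remains to show that $\mathbb EU\to\alpha$ for fixed $m$.

Write $\hat P_j'=\hat G_j(|Y_j|\wedge2\Lambda)$. Let $R_j$ be the number of BH rejections when the $j$th $p$-value is set to zero and the others are computed from $\hat G_j$. Put $\tau_j=\min(R_j,m)$.

On $\mathcal G_j$, either of the inequalities $\hat P_j\le\alpha m/p$ and $\hat P'_j\le\alpha m/p$ implies $P_j\le2\alpha m/p<G(\Lambda)$ for large $n$. Then $|Y_j|>\Lambda$, so $\hat G=\hat G_j$. For a fixed list of positive $p$-values, BH rejects $j$ exactly when its $p$-value is at most $\alpha R_j/p$, and in that case $R=R_j$. The $j$th term of $U$ thus equals
$$
\mathbb I(\mathcal G_j)\,\mathbb I(\hat P'_j\le\alpha\tau_j/p)/\tau_j .
$$
The triple $(\hat G_j,\mathcal G_j,\tau_j)$ is independent of $Y_j$. Conditionally on it, and on $\mathcal G_j$, the probability that $\hat P_j'\le\alpha\tau_j/p$ lies between the values $F_j[\alpha\tau_j/\{p(1\pm2\delta_n)\}]$. By (B.5), both are $\tau_jF_j(\alpha/p)\{1+o(1)\}$. Therefore, by (B.4),
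$$
\mathbb EU=\{1+o(1)\}\sum_{j\in\mathcal I_0}\Pr(\mathcal G_j)F_j(\alpha/p)\to\alpha.\qquad\square
$$

**Proof of Theorem 3.** We may assume $c<1/2$. Put $t_p=\{2\log(p/\beta_p)\}^{1/2}$, which tends to infinity and is $o(\sqrt n)$. Uniformly in $j\in\mathcal S$, the sample mean is $\mu_j+O_p(\sigma_j/\sqrt n)$ and the sample variance is $\sigma_j^2\{1+o_p(1)\}$. So, with probability tending to one, $|T_j|\ge(1+3c/4)t_p$, and hence $|Y_j|\ge(1+c/2)t_p$. In that case (A.1) gives
$$
P_j\le(\beta_p/p)^{(1+c/2)^2+o(1)}=o(\beta_p/p).
$$
By Markov's inequality and Theorem 1, a fraction $1-o_p(1)$ of $\mathcal S$ has $\hat P_j\le\alpha\beta_p/(4p)$. With probability tending to one, it follows that $R\ge\beta_p/2$ and that all these hypotheses are rejected. Since $\mathrm{FDP}=S(R)/R$, the result follows from (B.6) with $m=\beta_p/2$. $\square$

**Proof of Theorem 4.** Let $F_1$ be uniform on $[1-h,1+h]$, where $h=\min(1/2,1/A)$, and let $q=e^{-c\gamma/2}$. Let $F_0$ be the mixture of $F_1$, with weight $q$, and a point mass at $-q/(1-q)$. Then $F_0$ has mean zero and variance at least $q/4$, and (i) follows.

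Draw $\mathcal I_1$ uniformly among the sets of size $p_1$. Let $\mathcal C$ be the set of variables with no negative observation. A null variable belongs to $\mathcal C$ with probability $q^n\ge p^{-\gamma/2}$, so $|\mathcal C|\ge p^{1-\gamma/2}/2$ with probability tending to one.

The likelihood ratio of $F_1^{\otimes n}$ to $F_0^{\otimes n}$ equals $q^{-n}$ on $\mathcal C$ and vanishes elsewhere. Given the data, $\mathcal I_1$ is therefore uniform among the subsets of $\mathcal C$ of size $p_1$. When $\mathcal C$ is as large as above, every hypothesis is non-null with conditional probability at most $2p^{-\gamma/2}$. Thus any procedure satisfies
$$
\mathbb E(\mathrm{FDP})\ge\Pr(\text{some rejection})-o(1),
$$
where both sides are averaged over $\mathcal I_1$. This proves (ii). $\square$

### Appendix C: Proofs of the lemmas

**Proof of Lemma A.1.** Put $\zeta=za$. The entire function $e^{-\rho\zeta}(\cosh\zeta+\rho\sinh\zeta)-\cosh\zeta$ is divisible by $\rho\zeta^2$. For $|\zeta|\le1$ and $|\rho|\le1$, this gives
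$$
|\cosh\zeta+\rho\sinh\zeta|\le\exp\{\beta a^2+\operatorname{Re}(\rho\zeta)+C_1|\rho||\zeta|^2\}.
$$
For $|\zeta|>1$, use $|\sinh\zeta|\le|\cosh\zeta|+1\le2e^{\beta a^2}$. The left side is then at most $e^{\beta a^2}(1+2|\rho|)$, so the same bound holds if $C_1\ge3$. Multiply over $a=X_i/V$. These numbers have sum $Y$ and sum of squares at most one, which proves the main inequality.

Next, for real $t$ and $y$,
$$
|\cosh\{t(1+\mathrm iy)\}|^2=\cosh^2t-\sin^2(yt)\le e^{t^2}.
$$
This gives the first choice of $\beta$. For the second, consider $t^{-2}\log\{\cosh^2t-\sin^2(yt)\}$ with $1/2\le|y|\le3K$. As $t\to0$, it tends uniformly to $1-y^2\le3/4$. For $|t|\ge t_0>0$, it is at most $2t_0^{-2}\log\cosh t_0<1$. Its supremum is therefore less than one. $\square$

**Proof of Lemma A.2.** We remove the random denominator with the identity
$$
V^{-m}=\Gamma(m/2)^{-1}\int_0^\infty w^{m/2-1}e^{-wV^2}\,dw,
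$$
a standard device for moments of ratios. Sub-Gaussian bounds for $Y$ itself are due to Giné, Götze and Mason (1997); the point here is the range of $\rho$.

Write $[z^m]$ for a Taylor coefficient. With $u=\sqrt wX$, put
$$
\varphi_w(\zeta)=\mathbb E\big[\{\cosh(\zeta u)+\rho\sinh(\zeta u)\}e^{-u^2}\big].
$$
For $m\ge1$, the coefficient $[z^m]\Pi$ is $V^{-m}$ times a homogeneous polynomial of degree $m$ in the data. It is bounded, and it vanishes when $V=0$. Fubini's theorem and independence give
$$
[z^m]\Psi(z,\rho)=\frac1{\Gamma(m/2)}\int_0^\infty[\zeta^m]\varphi_w(\zeta)^n\,\frac{dw}w.\tag{C.1}
$$

For $|\zeta|=1$,
$$
\{\cosh(\zeta u)+\rho\sinh(\zeta u)\}e^{-u^2}=1+\rho\zeta u+(\zeta^2/2-1)u^2+O\{(1+|\rho|)u^2\min(1,|u|)\}.
$$
The linear term has mean zero, so
$$
|\varphi_w(\zeta)-1-(\zeta^2/2-1)w|\le C_2(1+|\rho|)\,w\Delta(w).
$$
Define
$$
w_n=(\Lambda^2/n)^{1/6},\qquad L_n=\min\big[1/w_n,\ 1/\{8C_2\Delta(w_n)\}\big].
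$$
Then $L_n\to\infty$. Under $2+\kappa$ moments, with $\kappa\le1$, we have $\Delta(w)=O(w^{\kappa/2})$, which gives the stated growth of $L_n$. From now on let $|\rho|\le L_n$.

*Small $w$.* For $w\le w_n$ and $|\zeta|=1$, we have $|\varphi_w|\le1-w/4$ and $|\varphi_w-1|\le2w$. Cauchy's estimate, applied to $\varphi_w^n-1$ and to $\varphi_w^n$, gives
$$
|[\zeta^m]\varphi_w^n|\le\min(2nw,e^{-nw/4}).
$$
This part of the integral in (C.1) is at most $C$.

*Large $w$.* For $w>w_n$, monotonicity and the maximum principle give $\varphi_w(0)\le\varphi_{w_n}(0)\le1-w_n/4$. On the circle $|\zeta|=t_n:=w_n^2/32$,
$$
|\varphi_w(\zeta)-\varphi_w(0)|\le4L_nt_n\,\mathbb E(|u|e^{-u^2/2})\le(w_n/8)\,\mathbb E(|u|e^{-u^2/2}).
$$
In particular $|\varphi_w(\zeta)|\le1-w_n/8$ there. Cauchy's estimate for $\varphi_w^n-\varphi_w(0)^n$ yields
$$
|[\zeta^m]\varphi_w^n|\le t_n^{-m}\,n\,e^{-(n-1)w_n/8}\,\mathbb E(|u|e^{-u^2/2}).
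$$
Moreover, $\int_0^\infty\mathbb E(|u|e^{-u^2/2})\,dw/w\le\sqrt{2\pi}$.

Now sum (C.1) over $m$, using $\Psi(0,\rho)=1$ and $\sum_{m\ge1}t^m/\Gamma(m/2)\le Ce^{2t^2}$. We obtain
$$
|\Psi(z,\rho)|\le Ce^{2|z|^2}+Cn\exp\{2|z|^2/t_n^2-(n-1)w_n/8\}.
$$
For $|z|\le K\Lambda$ we have $|z|^2/t_n^2=O(nw_n^2)=o(nw_n)$, while $nw_n\ge n^{5/6}$. The second term therefore tends to zero. $\square$

**Proof of Lemma A.3.** Put $\xi_i=xX_i/\sqrt n$, $u=\sum_i\xi_i$ and $v=\sum_i\xi_i^2$, so that $Y=u/\sqrt v$. Write $\langle\xi\rangle=\xi^2\min(1,|\xi|)$, and note that $n\mathbb E\langle\xi_1\rangle\le x^2\Delta(x^2/n)=o(x^2)$.

*Step 1: the tilt.* For $\theta\in\Theta=[3/4,5/4]\times[1/4,3/4]$, let $Q_\theta$ be the probability measure with density $\exp\{\theta_1u-\theta_2v-\ell(\theta)\}$. The $\xi_i$ remain i.i.d. under $Q_\theta$. The weight $W=\exp(\theta_1\xi-\theta_2\xi^2)$ satisfies
$$
W=1+\theta_1\xi+(\theta_1^2/2-\theta_2)\xi^2+O(\langle\xi\rangle),\qquad \xi W=\xi+\theta_1\xi^2+O(\langle\xi\rangle),
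$$
and also $\xi^2W=\xi^2+O(\langle\xi\rangle)$ and $|\xi|^kW=O(\langle\xi\rangle)$ for $3\le k\le6$. Hence, uniformly on $\Theta$,
$$
\begin{gathered}
\ell(\theta)=x^2\{\theta_1^2/2-\theta_2+o(1)\},\qquad \mathbb E_\theta u\sim\theta_1x^2,\qquad \mathbb E_\theta v\sim x^2,\\
\operatorname{Var}_\theta u\sim x^2,\qquad n\mathbb E_\theta|\xi_1|^k=o(x^2)\quad(3\le k\le6).
\end{gathered}\tag{C.2}
$$
The continuous map
$$
\theta\mapsto\Big(\theta_1-\frac{\mathbb E_\theta u-x\sqrt{\mathbb E_\theta v}}{x^2},\ \frac{\theta_1x}{2\sqrt{\mathbb E_\theta v}}\Big)=(1,\theta_1/2)+o(1)
$$
sends $\Theta$ into itself for large $n$. By Brouwer's theorem it has a fixed point $\theta=(1,1/2)+o(1)$. Write $Q=Q_\theta$, $v_0=\mathbb E_Qv$ and $u_0=\mathbb E_Qu=x\sqrt{v_0}$, and define
$$
\begin{gathered}
\lambda=\theta_1\sqrt{v_0},\qquad I=\theta_1u_0-\theta_2v_0-\ell(\theta),\\
N=\theta_1(u-u_0)-\theta_2(v-v_0),\qquad\eta=v/v_0-1,\qquad D=x\eta .
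\end{gathered}
$$
Then $\lambda\sim x$ and $I\sim x^2/2$. The original measure has density $e^{-I-N}$ with respect to $Q$, so the quantity in the lemma is $x\,\mathbb E_Q\{e^{H-N}f(H)\}$.

The fixed point equations give $\theta_1u=N+\lambda x(1+\eta/2)$. Therefore
$$
H=\frac N{\sqrt{1+\eta}}+\lambda x\Big(\frac{1+\eta/2}{\sqrt{1+\eta}}-1\Big).
$$
For $|\eta|\le1/2$ it follows that
$$
|H-N|\le|D||N|/x+D^2,\qquad|N|\le2|H|+2D^2.\tag{C.3}
$$

*Step 2: a local bound.* By (C.2), under every $Q_{\theta'}$ with $\theta'\in\Theta$, we have $\operatorname{Var}N\sim x^2$ and $\operatorname{Var}D=o(1)$. The Berry–Esseen error for $N$ is $o(x^2)/x^3=o(1/x)$. Thus $N$ falls in any interval of length $T\ge1$ with probability at most $CT/x$. Also, for fixed $a<b$,
$$
xQ(a\le N\le b)\to(b-a)/\sqrt{2\pi}.\tag{C.4}
$$
If $|s_1|,|s_2|\le x/8$, tilting $Q$ further by $\exp(s_1N/x+s_2D)$ gives another $Q_{\theta'}$ with $\theta'\in\Theta$. By Taylor's formula and the variance bounds, the normalizing constant is at most $\exp(2s_1^2+o(1)s_2^2)$. Hence, uniformly in such $s_1,s_2$ and in $T\ge1$,
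$$
x\,\mathbb E_Q\{e^{s_1N/x+s_2D}\psi(N/T)\}\le CT\exp(2s_1^2+o(1)s_2^2).\tag{C.5}
$$

*Step 3: $D$ is negligible.* We show that, for fixed $\delta\in(0,1]$,
$$
x\,\mathbb E_Q\{e^{H-N}\psi(H);\,|D|>\delta\}\to0.\tag{C.6}
$$
Fix a large $A$ and put $\eta_0=1/(10A)$. Split the event $\{|D|>\delta,\ |\eta|\le\eta_0\}$ according to $k-1<|D|\le k$, where $1\le k\le\eta_0x+1$. On the $k$th piece, $|D|\ge\delta k/2$, and (C.3) gives
$$
e^{H-N}\psi(H)\le Ck^4\exp\{k^2+k|N|/x+Ak|D|-A\delta k^2/2\}\,\psi(N).
$$
Apply (C.5) with $s_1=\pm k$ and $s_2=\pm Ak$. For large $n$, these pieces contribute at most
$$
C\sum_{k\ge1}k^4\exp\{(4-A\delta/2)k^2\},
$$
which tends to zero as $A\to\infty$.

The event $|\eta|>\eta_0$ contributes at most $xe^{I-\lambda x}\,\mathbb E(e^{\lambda Y};|\eta|>\eta_0)$. Since $I-\lambda x\sim-x^2/2$, it suffices to bound the last expectation by $\exp\{(1/2-c)x^2\}$ for some $c>0$ depending on $\eta_0$.

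If $\eta<-\eta_0$, then $V^2\le\{1-\eta_0+o(1)\}n$. By uniform integrability and Hoeffding's inequality for truncated squares, this has probability at most $e^{-c'n}$ for some $c'>0$. As $e^{\lambda Y}\le e^{\lambda\sqrt n}=e^{o(n)}$, this case is negligible.

If $\eta>\eta_0$, let $u'=\sum_i\xi_i\mathbb I(|\xi_i|\le1)$, $m=\#\{i:|\xi_i|>1\}$ and $t=\theta_1/\sqrt{1+\eta_0}$. The Cauchy–Schwarz inequality gives $Y\le u'/\sqrt v+\sqrt m$. For any fixed $e>0$, therefore,
$$
\lambda Y\le tu'_++e\lambda^2+m/(4e).
$$
The $i$th factor of $\exp\{tu'+m/(4e)\}$ equals $1+t\xi_i+t^2\xi_i^2/2+O(\langle\xi_i\rangle)$, with a constant depending on $e$. The same holds with $t=0$. Using $\exp(tu'_+)\le1+\exp(tu')$, we get
$$
\mathbb E(e^{\lambda Y};\eta>\eta_0)\le2\exp\Big[x^2\Big\{\frac1{2(1+\eta_0)}+e+o(1)\Big\}\Big].
$$
A small $e$ completes the proof of (C.6).

*Step 4: conclusion.* By (C.5) with $s_1=0$ and $s_2=\pm A$, and then letting $A\to\infty$, we have $xQ(a\le N\le b,\ |D|>\delta)\to0$. On $|D|\le\delta$, (C.3) gives $|H-N|\le\delta^2+o(1)$ whenever $H$ or $N$ is bounded. Combining these facts with (C.4) and (C.6), and letting $\delta\downarrow0$, proves the lemma for indicators of bounded intervals. Approximation by step functions extends it to compactly supported $f$.

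Finally, on $\{|D|\le1,\ |H|>T\}$ with $T\ge1$, (C.3) gives $e^{H-N}\psi(H)\le CT^{-2}e^{|N|/x}\psi(N/T)$. By (C.5), this region contributes at most $C/T$. Together with (C.6), this proves the lemma for all admissible $f$. Taking $f(h)=e^{-h}\mathbb I(h\ge s)$, and using $\lambda\sim x$ and monotonicity in $s$, gives (A.1). $\square$

**Proof of Lemma A.4.** Take $\lambda$ and $H$ from Lemma A.3. Fix $K\ge2$ and put $B=K\lambda$. Let $\chi$ be a fixed smooth function with $0\le\chi\le1$, equal to one on $[-1,1]$ and supported in $[-2,2]$. Define
$$
h(s)=e^{-\lambda s}\mathbb I(s\ge0),\qquad h_B(s)=\frac1{2\pi}\int\frac{\chi(\omega/B)}{\lambda+\mathrm i\omega}\,e^{\mathrm i\omega s}\,d\omega .
$$
The function $h_B$ is the convolution of $h$ with a kernel of fixed $L^1$ norm, so $|h-h_B|\le C$. The Fourier transform of $h-h_B$ vanishes for $|\omega|\le B$, and its second derivative is at most $C|\omega|^{-3}$ in modulus. Hence $s^2|h(s)-h_B(s)|\le C/B^2$. Together these bounds give $|h(s)-h_B(s)|\le C\psi(Bs)$.

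Multiply by $e^{\lambda s}$, set $s=Y-x$, and take expectations. With
$$
J=\frac1{2\pi}\int\chi(\omega/B)\,M(\lambda+\mathrm i\omega)\,e^{-(\lambda+\mathrm i\omega)x}\,\frac{d\omega}{\lambda+\mathrm i\omega},
$$
Lemma A.3 yields
$$
|\Pr(Y\ge x)-J|\le C\,\mathbb E\{e^H\psi(KH)\}\le\{C/K+o(1)\}\Pr(Y\ge x).\tag{C.7}
$$

Let $J_0$ be the integral in the statement of the lemma. By Cauchy's theorem, $J-J_0$ is a sum of integrals along paths of total length $O(Kx)$. On these paths $\operatorname{Re}z$ lies between $x$ and $\lambda$, and $x\le|\operatorname{Im}z|\le2K\lambda$. In particular $|z|\le4Kx$.

For such $z$, the second choice of $\beta$ in Lemma A.1 and the exponential bound in Lemma A.2 give
$$
\max_{|\rho|=r}|\Psi(z,\rho)|\le C\exp\{(1/2-c_K)(\operatorname{Re}z)^2+(C_1+2)r|z|^2\},\qquad0<r<1 .
$$
Fix $r$ so small that $16K^2(C_1+2)r\le c_K/4$. On $|\rho|=L_n$ we have $|\Psi(z,\rho)|\le Ce^{32K^2x^2}$, by Lemma A.2. Apply Hadamard's three-circles theorem to the polynomial $\Psi(z,\cdot)$ with radii $r<1<L_n$. The outer circle receives the weight $\log(1/r)/\log(L_n/r)$, which tends to zero. Hence, for large $n$,
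$$
|M(z)|=|\Psi(z,1)|\le\exp\{(1/2-c_K/2)x^2\}.
$$
Since $|e^{-zx}|=\exp\{-x^2+o(x^2)\}$ and $|z|\ge x$ on the paths, (A.1) gives
$$
|J-J_0|\le CK\exp\{-(1+c_K)x^2/2+o(x^2)\}=o\{\Pr(Y\ge x)\}.
$$
Combine this with (C.7), and let $K\to\infty$. $\square$
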